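\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Comm}{Comm}

\title[Commensurability for two-dimensional hyperbolic RACGs]{Commensurability for two-dimensional hyperbolic right-angled Coxeter groups}
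\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to abstract commensurability, the right-angled Coxeter groups whose defining graphs have no triangles and no squares, and we show that commensurability of two such groups is decidable. For $1$-ended groups that split over a $2$-ended subgroup, the criterion is the existence of a balanced coloring of the two JSJ trees. This extends the classification by Dani, Stark and Thomas, for $3$-convex generalized $\Theta$-graphs and cycles of these, to arbitrary JSJ graphs and arbitrary rigid vertex groups. To handle the rigid vertex groups, we prove that their commensurations are uniform quasi-isometries, and that finitely many commensurations of computably bounded index match up their peripheral subgroups in an exactly equidistributed way.
\end{abstract}

\maketitle

\section{Introduction}

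Groups that have isomorphic subgroups of finite index are said to be \emph{(abstractly) commensurable}. In this paper we solve the commensurability problem for hyperbolic right-angled Coxeter groups of dimension at most two.

A finite simplicial graph $\G$ with vertex set $S$ defines the \emph{right-angled Coxeter group} $W_\G$. It is generated by involutions $s\in S$, two of which commute when they are adjacent in $\G$. This group is hyperbolic, with Davis complex of dimension at most $2$, exactly when $\G$ has no triangles and no squares, that is, when $\G$ has girth at least $5$.

\begin{thm}\label{thm:main}
There is an algorithm which, given finite graphs $\G$ and $\G'$ of girth at least $5$, decides whether $W_\G$ and $W_{\G'}$ are commensurable.
\end{thm}

Dani, Stark and Thomas~\cite{DST} studied the graphs of girth at least $5$ for which $W_\G$ is $1$-ended, is not cocompact Fuchsian, and splits over a $2$-ended subgroup; this is their Assumption~1.1. They obtained the commensurability classification for two families of such graphs, the $3$-convex generalized $\Theta$-graphs and the $3$-convex cycles of generalized $\Theta$-graphs \cite[Theorems~1.8 and~1.12]{DST}. For these families the JSJ graph has diameter at most $4$ and no rigid vertices. Theorem~\ref{thm:class} below gives necessary and sufficient conditions for \emph{all} graphs satisfying their Assumption~1.1. It requires no convexity, allows subdivided copies of $K_4$, and puts no restriction on the rigid vertex groups, which may for instance have Sierpi\'nski carpet or Menger curve boundary. Theorem~\ref{thm:main} also covers the groups that do not split, and those with infinitely many ends.

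We now outline the proofs; precise statements are in Section~\ref{sec:statements}. Our criterion asks for a coloring of the two JSJ trees, together with weights satisfying some linear equations. For necessity, the colors are the orbits of the commensurator and the weights are the stationary distribution of a Markov chain. For sufficiency, we glue common covers of vertex spaces with multiplicities given by products of weights, as in Leighton's theorem~\cite{Leighton}.

Most of the work concerns the rigid vertex groups, about which we need two facts. The first, Theorem~\ref{thm:uniform}, is that their commensurations are quasi-isometries with uniform, computable constants. We prove that a commensuration is well behaved at most points, and then use a random walk to pass from most points to all points. The second, Theorem~\ref{thm:equi}, supplies commensurations that match the edge groups in exactly the proportions needed for gluing. Here we use the reflections. The complement of a wall in the boundary may have many components, which we call \emph{flaps}, and the commensurator can be cut and pasted along them. This lets us organize the local data of all commensurations into a quotient of a right-angled building, to which we apply Agol's theorem~\cite{Agol}.

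We conclude this part of the introduction with earlier work. The results of \cite{DST} build on those of Crisp--Paoluzzi~\cite{CP} and Stark~\cite{Stark1}. Malone~\cite{Malone} and Dani--Thomas~\cite{DT} gave quasi-isometry classifications, and Stark~\cite{Stark2} found further necessary conditions for commensurability in the absence of rigid vertices. When there are no hanging vertices, Taam--Touikan~\cite{TT} and Shepherd--Woodhouse~\cite{SW} proved that quasi-isometry implies commensurability if the rigid vertex groups are, respectively, closed surface groups or virtually free. The use of equidistributed covers of rigid vertex spaces, together with omnipotence, comes from \cite{SW}. For free groups, Theorem~\ref{thm:uniform} is, apart from computability, due to Cashen--Macura~\cite{CM}. Lazarovich, Suraj Krishna and Mj~\cite{LKM} have bounded the \emph{average} distortion of commensurations of residually finite, geometrically rigid hyperbolic groups. Lemma~\ref{lem:average} is a relative and effective version of such a bound, and the counting of defects in its proof is modeled on Lazarovich~\cite{Laz}. Removing holonomy along the walls of a building by separability is an idea of Haglund~\cite{Haglund}; see also Shepherd~\cite{Shepherd}.

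\subsection{Definitions and statements of results}\label{sec:statements}

Let $W=W_\G$, where $\G$ has girth at least $5$. Suppose that $W$ is $1$-ended, is not cocompact Fuchsian, and splits over a $2$-ended subgroup. Its JSJ tree $T$ is bipartite (see Section~\ref{sec:jsj}). The \emph{Type~1} vertices have finite valence and $2$-ended stabilizers, and each \emph{Type~2} vertex is either \emph{hanging} or \emph{rigid}. We write $W_x$ for the stabilizer of a vertex or edge $x$.

Each edge $e$ at a Type~2 vertex $v$ determines a pair of points $\partial W_e\subset\partial W_v$, which we call a \emph{line}. A \emph{commensuration} between two hyperbolic groups with lines is a homeomorphism of their boundaries which is induced by an isomorphism of finite-index subgroups and which carries the set of lines onto the set of lines.

\begin{definition}[Balanced coloring]\label{def:balanced}
Let $W$ and $W'$ be as above, with JSJ trees $T$ and $T'$. Consider a coloring of the vertices and edges of $T\sqcup T'$ which is invariant under $W$ and $W'$ and uses the same colors on both trees. We require that vertices of the same color be of the same kind (Type~1, hanging or rigid), and that the color of an edge determine the colors of its endpoints.

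Consider also an invariant assignment of a \emph{weight} $w(c)>0$ to each Type~1 vertex $c$. For a finite-index subgroup $J\le W_c$ put $w(J)=[W_c:J]\,w(c)$, and for an edge $e$ put $w(e)=w(W_e)$; likewise in $T'$. These data form a \emph{balanced coloring} if the following hold.
\begin{enumerate}
\item[(B1)] Type~1 vertices of the same color have the same number of edges of each color.
\item[(B2)] For each edge color $\eps$, the ratio
\[
\frac{1}{|\chi(W_v)|}\sum_{e} w(e),
\]
summed over the $W_v$-orbits of edges of color $\eps$ at $v$, is the same for all hanging vertices $v$ of a given color, in both trees.
\item[(B3)] If $e$ and $e'$ are edges of the same color in $T\sqcup T'$, at rigid vertices $v$ and $v'$, then there is a color-preserving commensuration between the stabilizers of $v$ and $v'$ which takes $e$ to $e'$, and which takes a finite-index subgroup of the stabilizer of $e$ to a subgroup of the same weight.
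\end{enumerate}
\end{definition}

\begin{thm}\label{thm:class}
Let $W$ and $W'$ be right-angled Coxeter groups defined by graphs of girth at least $5$. Suppose that each is $1$-ended, is not cocompact Fuchsian, and splits over a $2$-ended subgroup. Then $W$ and $W'$ are commensurable if and only if their JSJ trees admit a balanced coloring.
\end{thm}

\begin{example}
Take two $3$-convex generalized $\Theta$-graphs with the same number of branches, and give the $i$th branches the $i$th color. Then (B2) says that $w(c)/|\chi_i|=w(c')/|\chi_i'|$ for all $i$, where $\chi_i$ and $\chi_i'$ are the Euler characteristics of the branch groups. This is the proportionality of Euler characteristic vectors in \cite[Theorem~1.8]{DST}.
\end{example}

Condition (B3) is decidable, and amounts to a linear equation in the weights (Section~\ref{sec:algorithm}). To treat rigid vertex groups and groups that do not split at the same time, we make the following definition.

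\begin{definition}[Rigid pair]
Let $\G$ have girth at least $5$ and no vertex adjacent to all the others, and suppose $W=W_\G$ is non-elementary. Let $\G^+$ be obtained from $\G$ by joining some (possibly no) pairs of non-adjacent vertices. The \emph{lines} are the $W$-translates of the sets $\partial\langle a,b\rangle$, where $ab$ is an added edge; we write $\cL$ for the set of lines. Let $D$ be the quotient of $\partial W$ in which each line is collapsed to a point. We call $(W,\cL)$ a \emph{rigid pair} if $D$ is connected and locally connected, and no set of at most two points separates it.
\end{definition}

\begin{thm}\label{thm:uniform}
Given two rigid pairs, one can compute $K$ such that every commensuration between them is induced by a $(K,K)$-quasi-isometry.
\end{thm}

Let $C$ be a group of self-commensurations of a rigid pair, containing $W$. A \emph{length function} on a $C$-orbit of lines assigns a positive number to each $2$-ended subgroup of $C$ commensurable with the $W$-stabilizer of a line in the orbit, and is invariant under conjugation and multiplicative in the index. Length functions exist and are unique up to scale. Indeed, by Theorem~\ref{thm:uniform} no commensuration conjugates $g^m$ to $g^n$ with $g$ of infinite order and $|m|\ne|n|$, since its powers would not be uniform. If $H\le C$ is commensurable with $W$, the \emph{length} of an $H$-orbit of lines, or of oriented lines, is the length of the corresponding stabilizer in $H$.

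\begin{thm}\label{thm:equi}
Let $(W,\cL)$ be a rigid pair with a $W$-invariant coloring of its lines. Let $C$ be its group of color-preserving self-commensurations, and let $H\le C$ be torsion-free and commensurable with $W$. Then there are a finite nonempty right $W$-set $\Omega$ and an equivariant map $\Omega\to H\bs C$, written $\omega\mapsto H\varphi_\omega$, with the following property. For each oriented line $\ell$, as $b$ ranges over the $H$-orbits in $C\ell$, the number of $\omega$ with $\varphi_\omega\ell\in b$ is proportional to the length of $b$.

If $H=\psi^{-1}[W',W']\psi$ for a commensuration $\psi$ to a rigid pair $(W',\cL')$, then $|\Omega|$ can be taken to be at most a number computable from the two pairs.
\end{thm}

\section{Preliminaries}

Section~\ref{sec:davis} fixes notation for the Davis complex, Section~\ref{sec:jsj} recalls JSJ decompositions, and Section~\ref{sec:covers} states the results on finite covers that we use. Section~\ref{sec:centers} contains a counting lemma.

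\subsection{The Davis complex}\label{sec:davis}

A reference is \cite{Davis}. Let $W=W_\G$ with $\G$ of girth at least $5$. The Davis complex $\Sigma$ is a CAT(0) square complex whose $1$-skeleton is the Cayley graph of $W$. We call its vertices \emph{chambers}. We write $d$ for the word metric, $B(x,r)$ for balls, and $(a\cdot b)_x$ for Gromov products, and we fix a hyperbolicity constant $\delta$ valid for $W\cup\partial W$. The commutator subgroup $[W,W]$ is torsion-free and has finite index.

Each reflection has a wall, which divides $W$ into two convex half-spaces. The limit sets of the two half-spaces meet in the limit set of the wall, and this is the fixed set of the reflection in $\partial W$. Since $\G$ has girth at least $5$, distinct walls have disjoint limit sets. For $s\in S$, let $\Lambda_s$ be the limit set of the half-space of $s$ that does not contain $1$. If $t\notin\st(s)$, then $\Lambda_s\cap\Lambda_t=\emptyset$.

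For a rigid pair, a \emph{track} is a geodesic $x\langle a,b\rangle$ with $ab$ an added edge of $\G^+$. Each line is the pair of ends of one or two tracks, and distinct lines have no end in common. A line whose ends lie on opposite sides of a wall is reversed by the reflection in that wall, so is a fixed point in $D$. Hence folding by $s$ is a continuous retraction of $D$ onto the image of $\Lambda_s$.

\subsection{JSJ decompositions}\label{sec:jsj}

Let $W$ be $1$-ended and not cocompact Fuchsian. Bowditch~\cite{Bow} constructs a tree from the topology of $\partial W$. We insert a vertex in each edge that joins a hanging vertex to a rigid one, and call the result $T$. The group $\Homeo(\partial W)$ acts on $T$, preserving the kinds of vertices. The stabilizer of a hanging vertex is virtually the fundamental group of a compact hyperbolic surface, with the incident edge groups as boundary subgroups. If $W$ does not split over a $2$-ended subgroup, then $\partial W$ has no local cut points \cite{Bow}, and $(W,\emptyset)$ is a rigid pair.

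Dani and Thomas~\cite{DT} show how to read the decomposition from $\G$; in particular, the rigid vertex groups and their incident edge groups are special subgroups. A rigid vertex group does not split over a finite or $2$-ended subgroup relative to its incident edge groups, and is not hanging. Its Bowditch boundary $D$ relative to these groups is therefore connected and locally connected, and has no cut point and no cut pair; see \cite{Bow2} and \cite[Section~5]{Barrett}. So after dividing by its center, which has order at most $2$ and does not affect commensurations, it is a rigid pair.

\subsection{Finite covers}\label{sec:covers}

We use the following three results.
\begin{enumerate}
\item[(F1)] A hyperbolic group acting properly and cocompactly on a CAT(0) cube complex is virtually special, and its quasiconvex subgroups are separable \cite{Agol,HW}.
\item[(F2)] (Omnipotence.) Let $g_1,\dots,g_k$ be elements of infinite order in a virtually special hyperbolic group, no two of which have conjugate nontrivial powers. There is $m\ge1$ such that, for all positive integers $e_1,\dots,e_k$, there is a finite quotient in which each $g_i$ has order $me_i$ \cite{Wise}, \cite[Theorem~1.2]{Shepherd2}.
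\item[(F3)] Let $F$ be a compact orientable surface with positive genus and nonempty boundary, and choose a partition of $n$ for each boundary circle. There is a connected $n$-fold cover of $F$ with these boundary degrees if and only if the total number of parts has the parity of $n\chi(F)$ \cite[Lemma~3.2]{Neumann}.
\end{enumerate}

\subsection{Counting centers}\label{sec:centers}

The next lemma is a relative of a lemma of Benjamini and Schramm~\cite{BS}.

\begin{lemma}\label{lem:centers}
Given $\rho$, one can compute $K$ with the following property. For each finite $A\subset W\cup\partial W$, there are at most $K|A|$ chambers $x$ at which some three points of $A$ have pairwise Gromov products at most $\rho$.
\end{lemma}

\begin{proof}
Replace the boundary points in $A$ by distant chambers. In a geodesic spanning tree rooted at $1$, the paths from $1$ to $A$ form a union of at most $2|A|$ arcs, which meet only at endpoints and have the points of $A$ among their endpoints. Discard the $O(|A|)$ chambers $x$ within a large bounded distance of an endpoint. For any remaining $x$, the paths to two of its three points pass near $x$ and diverge there, along two distinct arcs. This pair of arcs determines $x$ up to bounded distance. The two paths fellow-travel before reaching $x$, so whichever arc starts later starts at bounded distance from the other. Hence there are $O(|A|)$ such pairs.
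\end{proof}

\section{Commensurations of rigid pairs are uniform}\label{sec:uniform}

In this section we prove Theorem~\ref{thm:uniform}. Let $(W,\cL)$ and $(W',\cL')$ be rigid pairs; we may assume that $\cL$ and $\cL'$ are both empty or both nonempty. In Section~\ref{sec:marks} we define a discrete set permuted by commensurations. Section~\ref{sec:cuts} extracts a combinatorial consequence of rigidity. We use it in Section~\ref{sec:most} to control a commensuration at most points, and we finish in Section~\ref{sec:all}. The letter $K$ denotes computable constants that do not depend on the commensuration.

\subsection{Marks}\label{sec:marks}

If $\cL\ne\emptyset$, a \emph{mark} is a line, and it is \emph{located} in a ball if one of its tracks meets the ball. If $\cL=\emptyset$, a mark is a nonzero class in $H^2_c(\Sigma;\Z/2)$, and it is located in a ball if it has a representative all of whose squares meet the ball. Commensurations carry marks to marks, and finitely many marks are located in any ball.

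Let $\tau_x$ be the tuple of marks located in $B(x,M_0)$. We can choose $M_0$ so that $\tau_x$ \emph{pins} $x$: if all entries of $\tau_x$ are located in $B(y,R)$, then $d(x,y)$ is bounded by a computable function of $R$. For lines, this holds as soon as $\tau_x$ contains two of them. If $\cL=\emptyset$, then $W$ is $1$-ended and not Fuchsian, so $\G$ has an induced cycle, which gives a convex plane in $\Sigma$ with stabilizer of infinite index. The plane is a locally finite $2$-cycle, so every representative of the class of one of its squares meets it. It now suffices that $B(x,M_0)$ meet two translates of the plane which are far apart.

\subsection{Stable cuts}\label{sec:cuts}

Fix a basis $a_1,a_2,a_3$ of a quasiconvex free subgroup of $W$, and call the six chambers $xa_i^{\pm1}$ the \emph{partners} of $x$. A \emph{cut} is a function from a subset of $W$ to $\Z/2$. It is \emph{stable} if each chamber whose partners all lie in the domain has the same value as at least three of them. A chamber is \emph{active} if it has a neighbor with a different value.

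For $R>0$, an \emph{$R$-exit} of a cut is one of the following:
\begin{enumerate}
\item[(a)] an active chamber $y$ with $d(1,y)\ge R$, in which case $y$ is its \emph{representative}; or
\item[(b)] a track whose first and last chambers in $B(1,R)$ have different values, in which case these two chambers are its representatives.
\end{enumerate}

\begin{lemma}\label{lem:exits}
One can compute $\rho_0$ and $r\ge R_0:=1000(\rho_0+\delta+1)$ with the following property. Each stable cut on $B(1,r)$ for which $1$ is active has three $R_0$-exits such that representatives of different exits have Gromov product at most $\rho_0$ at $1$.
\end{lemma}

\begin{proof}
For given $\rho_0$ and $r$ the property is a finite check, so we need only prove that such numbers exist. By compactness, it suffices to find $\rho_0$ that works for all stable cuts defined on the whole of $W$.

Let $\Lambda\subset\partial W$ be the limit set of the active chambers of such a cut. The cut extends to a locally constant function on $\partial W\setminus\Lambda$. Let $E\subset D$ consist of the image of $\Lambda$ and the lines whose two ends have different values. Then the cut descends to a locally constant function on $D\setminus E$.

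Fix a metric on $D$. We claim that there is $\eta>0$, independent of the cut, such that $E$ is not contained in two $\eta$-balls. For $x\in B(1,1)$, consider the $30$ branches of the tree $x\langle a_1,a_2,a_3\rangle$ that begin two steps from $x$. Their limit sets are disjoint, and each point of $D$ has at most two preimages in $\partial W$. So there is $\eta_1>0$ such that each $\eta_1$-ball in $D$ meets the images of at most two of these limit sets. By stability, at least six of the branches contain a ray from $x$ on which the cut is constant. Given $\zeta,\zeta'\in D$, one of these rays therefore ends outside the $\eta_1$-balls about $\zeta$ and $\zeta'$. Doing this for $x=1$ and for a neighbor with the other value, we obtain two endpoints $\xi_0$ and $\xi_1$. Since $D$ is compact and locally connected and no two points separate it, there is $\eta\le\eta_1$ such that, for all $\zeta$ and $\zeta'$, the complement of their $\eta_1$-balls lies in one component of the complement of their $\eta$-balls. If $E$ lay in these $\eta$-balls, then $\xi_0$ and $\xi_1$ would have different values and lie in one component of $D\setminus E$. This proves the claim.

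So $E$ contains three points at pairwise distance at least $\eta$, and the Gromov products between their preimages in $\partial W$ are uniformly bounded. A point of $\Lambda$ is a limit of exits of type (a). A line in $E$ whose ends have different values has a track which either is an exit of type (b) or contains an exit of type (a). In all cases the representatives have Gromov product at least $R_0-O(\delta)$ with a preimage of the given point. The lemma follows.
\end{proof}

For the rest of this subsection, let $\alpha$ be a finitely supported $1$-cochain on $\Sigma$ with $\Z/2$ coefficients. Let $Z$ be a finite set of chambers such that, for $x\notin Z$, the restriction of $\alpha$ to $B(x,r)$ is the coboundary of a stable cut. We call the endpoints of the edges in the support of $\alpha$ active, and we call a track \emph{odd} if $\alpha$ sums to $1$ along it. Put $\rho_1=\rho_0+10\delta$.

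\begin{lemma}\label{lem:three}
Let $x\notin Z$ be active. Then there are three objects, each a chamber of $Z$ or the pair of ends of an odd track, such that points from different objects have Gromov product at most $\rho_1$ at $x$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:exits} at an active chamber $y\notin Z$. An exit of type (b) that is not odd has an active chamber beyond one of its representatives. So each exit either is an odd track, or leads to an active chamber at distance at least $R_0$ from $y$, in the direction of a representative.

Starting from each of the three exits at $x=x_0$, we build a sequence $x_0,x_1,\dots$ of active chambers. If $x_i\notin Z$, then at most one of the three exits at $x_i$ has a representative whose Gromov product with $x_{i-1}$ exceeds $\rho_0+\delta$, and we continue through another. By the choice of $R_0$, the sequence is a quasigeodesic which moves steadily away from $x$. Since $\alpha$ has finite support, it stops at a chamber of $Z$ or at an odd track. This chamber, or each end of this track, has Gromov product at least $R_0/2$ at $x$ with a representative of the initial exit.
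\end{proof}

\subsection{Control at most points}\label{sec:most}

Fix $M\ge M_0$; in this subsection constants may depend on $M$. For small $\epsilon>0$ there is an equivariant family of visual metrics $\varrho_p$ on $W'\cup\partial W'$, indexed by $p\in W'$, with $\varrho_p(a,b)\asymp e^{-\epsilon(a\cdot b)_p}$ for $a\ne b$. Choose $M_1$ large compared with $M+\delta$. Choose $\theta_0>0$ so that $\varrho_p(a,b)>2\theta_0$ whenever $a\neq b$ and a geodesic $[a,b]$ meets $B(p,M_1)$. Then choose $\rho\ge M_1$ so that $\varrho_p(a,b)>\theta_0$ implies $d(p,[a,b])\le\rho$.

A \emph{gate} is a pair $q=(p,\theta)\in W'\times[\theta_0,2\theta_0]$. We give the set of gates the product of counting measure and normalized Lebesgue measure. Define $\sigma_q(a,b)\in\Z/2$ to be $1$ exactly when $\varrho_p(a,b)>\theta$. A triple $(a,b,c)$ is \emph{defective} for $q$ if $\sigma_q(a,b)+\sigma_q(b,c)+\sigma_q(c,a)=1$. A line of $W'$ \emph{crosses} $q$ if $\sigma_q=1$ on its pair of ends. At most $K$ lines cross any gate.

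\begin{lemma}\label{lem:gates}
For any triple and any $R\ge0$, the gates $(p,\theta)$ for which the triple is defective and $p$ is at distance at least $R$ from its center have measure at most $Ke^{-\epsilon R}$.
\end{lemma}

\begin{proof}
The point $p$ lies near one of the three legs of the triangle, say the leg toward $a$. There are boundedly many such $p$ at distance $j$ from the center, and for them $\varrho_p(b,c)\le Ke^{-\epsilon j}$. When this is less than $\theta_0$, the number $\theta$ must lie between $\varrho_p(a,b)$ and $\varrho_p(a,c)$, which differ by at most $Ke^{-\epsilon j}$.
\end{proof}

Now let $\varphi$ be a commensuration, conjugating $H_1\le W$ to $H_2\le W'$. We may assume that $H_1$ is torsion-free and normal, and contains no $a_i$. Put $n=[W:H_1]$ and $n'=[W':H_2]$. Among the equivariant maps $f\colon W\to W'$, choose one minimizing
\[
\sum_{x\in H_1\bs W}\ \sum_{i=1}^3 d(f(x),f(xa_i)).
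\]
Then $f$ is a quasi-isometry extending $\varphi$. For each gate, $\alpha_q(xy)=\sigma_q(f(x),f(y))$ defines a finitely supported cochain on $\Sigma$. We call a chamber $x$ \emph{singular} for $q=(p,\theta)$ if one of the following holds.
\begin{enumerate}
\item[(S1)] Some triple in $f(B(x,r))$ is defective.
\item[(S2)] The set $f(B(x,r))$ meets $B(p,4\rho)$.
\item[(S3)] For some edge $xy$ of a track and some end $\xi$ of that track, $(f(x),f(y),\varphi\xi)$ is defective.
\item[(S4)] The chamber $x$ is active for $\alpha_q$, and two distinct lines located in $B(x,r)$ have images crossing $q$.
\end{enumerate}
Let $Z_q$ be the set of singular chambers. Distinct lines have bounded overlap, so Lemma~\ref{lem:gates} gives, for all $x$ and $R$,
\begin{equation}\label{eq:sing}
\begin{gathered}
\operatorname{meas}\{q: x\in Z_q\}\le K,\\
\operatorname{meas}\{q: x\in Z_q,\ d(p,f(x))>\diam f(B(x,r))+R\}\le Ke^{-\epsilon R}.
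\end{gathered}
\end{equation}
Integrating over the gates modulo $H_2$, which have total measure $n'$, we obtain
\begin{equation}\label{eq:total}
\int|Z_q|\,dq\le Kn.
\end{equation}
In particular $Z_q$ is finite for almost every $q$. From now on we ignore null sets of gates.

The pair $(\alpha_q,Z_q)$ satisfies the hypothesis of Lemma~\ref{lem:three}. Indeed, if $x\notin Z_q$, then by (S1) the cochain $\alpha_q$ is the coboundary of $y\mapsto\sigma_q(f(x),f(y))$ on $B(x,r)$. Suppose this cut differs at $y$ from four partners of $y$. Then $p$ is within $\rho$ of the geodesics from $f(y)$ to their images. Redefining $f(y)$ to be $p$, equivariantly, changes the minimized sum by at most $8\rho-2d(f(y),p)$. So $d(f(y),p)\le4\rho$, contrary to (S2).

Next, suppose that a track with ends $\xi^\pm$ contains no singular chamber. By (S3), the sum of $\alpha_q$ along it telescopes to $\sigma_q(\varphi\xi^-,\varphi\xi^+)$. Thus:
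\begin{equation}\label{eq:odd}
\text{a track missing $Z_q$ is odd if and only if the image of its line crosses $q$.}
\end{equation}

\begin{lemma}\label{lem:local}
If $Z_q\subset B(z,R)$, then the preimage of every mark located in $B(p,M)$ is located in $B(z,R+K)$. Moreover, $Z_q\ne\emptyset$.
\end{lemma}

\begin{proof}
We first show that all active chambers lie in $B(z,R+R_0)$. Otherwise, let $x$ be an active chamber farthest from $z$. Then $x\notin Z_q$, so Lemma~\ref{lem:three} gives three objects. At most one of them contains a point $y$ with $(y\cdot z)_x>\rho_1+\delta$. Every chamber of $Z_q$ is such a point, and so is one end of any track that meets $Z_q$. The same holds for an odd track missing $B(x,r)$. Indeed, such a track contains an active chamber $y$, and $d(y,z)\le d(x,z)$ gives $(y\cdot z)_x\ge d(x,y)/2\ge r/2$. Hence two of the objects come from odd tracks that meet $B(x,r)$ and miss $Z_q$. By \eqref{eq:odd}, $x$ satisfies (S4), a contradiction.

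A line located in $B(p,M)$ crosses $q$. By \eqref{eq:odd}, each track of its preimage contains a singular or an active chamber, as required. If $\cL=\emptyset$, extend $f$ to a proper cellular map $\Sigma\to\Sigma'$ that sends edges to geodesics and sends each square uniformly close to the image of its boundary. The pullback of a cocycle located in $B(p,M)$ is supported on squares having an edge whose image meets $B(p,M_1)$. The endpoints of such an edge are active, or singular by (S2). This proves the first statement.

If $Z_q$ were empty, the first statement would hold for every $z$, with $R=0$. This is impossible, as $\tau_p$ pins $p$ and $\varphi$ is induced by a quasi-isometry.
\end{proof}

\begin{lemma}\label{lem:average}
We have $n'\le Kn$ and $n\le Kn'$. For each $k$, the average of $\diam f(B(x,k))$ over $x\in H_1\bs W$ is at most a computable number depending only on $k$.
\end{lemma}

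\begin{proof}
The first inequality follows from \eqref{eq:total} and $Z_q\neq\emptyset$, and the second follows by symmetry. By \eqref{eq:odd} there are at most $K|Z_q|$ odd tracks. So by Lemmas~\ref{lem:three} and~\ref{lem:centers}, the support of $\alpha_q$ has at most $K|Z_q|$ edges. An edge $xy$ lies in this support for a set of gates of measure at least $d(f(x),f(y))$. Hence by \eqref{eq:total}, the sum of $d(f(x),f(y))$ over the $H_1$-orbits of edges is at most $Kn$.
\end{proof}

\begin{prop}\label{prop:most}
Given $M$ and $\kappa>0$, one can compute $R$ such that the following holds for every commensuration $\varphi$. For all but a proportion $\kappa$ of the $p\in H_2\bs W'$, the preimages of the marks located in $B(p,M)$ are located in a single ball of radius $R$.
\end{prop}

\begin{proof}
Let $g\colon W'\to W$ be the map constructed in the same way from $\varphi^{-1}$. After shrinking $H_1$ and $H_2$ both maps are equivariant, and this does not change any averages. Put $h=g\circ f$.

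Given $k$ and $L$, call $x$ \emph{displaced} if $\diam h(B(x,k))\le L$ and $d(x,h(x))>L+K$. We claim that at most a proportion $Kke^{-k/K}$ of the $x\in H_1\bs W$ are displaced, whatever $L$ is. If $x$ is displaced, then the tree $x\langle a_1,a_2,a_3\rangle$ contains at least $e^{k/K}/K$ chambers $y\in B(x,k)$ with $(y\cdot h(x))_x$ bounded. For these $y$, the chamber $x$ lies at bounded distance from $[y,h(y)]$. So each $y$ arises from at most $Kk$ chambers $x$, and the claim follows by counting pairs modulo $H_1$.

We now discard gates $q=(p,\theta)$ four times, each time a proportion at most $\kappa/4$. By \eqref{eq:sing} and Lemma~\ref{lem:average}, a small proportion of the chambers $x$ can be singular only for a small proportion of the gates.
\begin{enumerate}
\item Using \eqref{eq:sing}, Lemma~\ref{lem:average} and Markov's inequality, choose $R_1$ and discard the gates having some $x\in Z_q$ with $d(p,f(x))>R_1$.
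\item Choose $k$ large, and discard the gates having a displaced singular chamber. The bound here does not depend on $L$, which is chosen in (4).
\item Choose $R_2$, and discard the gates having some $x\in Z_q$ with $\diam f(B(x,k))>R_2$.
\item Choose $L$, and discard the gates with $\diam g(B(p,R_1+R_2))>L$.
\end{enumerate}
For a remaining gate, each $x\in Z_q$ has $\diam h(B(x,k))\le L$ and is not displaced. Therefore $d(x,g(p))\le 2L+K$. Now apply Lemma~\ref{lem:local} with $z=g(p)$.
\end{proof}

\subsection{Control at all points}\label{sec:all}

\begin{prop}\label{prop:all}
Given $M$, one can compute $R$ such that, for every commensuration $\varphi$ and every $p\in W'$, the preimages of the marks located in $B(p,M)$ are located in a single ball of radius $R$.
\end{prop}

\begin{proof}
We may assume that $p=1$ and $M\ge M_0$. Let $\tau$ be the tuple of marks located in $B(1,M)$. Let $C$ be the group of self-commensurations of $(W,\cL)$, and put $H=[W,W]$ and $H'=[W',W']$. The index ratio $n/n'$ is a homomorphism $C\to\mathbb R_{>0}$. It is bounded by Lemma~\ref{lem:average}, hence trivial.

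Since $\tau$ pins $1$, the group $H$ acts freely on $C\varphi^{-1}\tau$. Let $\cO$ be the set of orbits. For $c\in C$, let $P_c$ be the Markov operator on $\cO$ that sends the orbit of $\tau'$ to the orbit of $c^{-1}h\tau'$, where $h$ is uniformly random in $H$ modulo a sufficiently small finite-index subgroup. The action is free and $c$ preserves indices, so $P_{c^{-1}}$ is the transpose of $P_c$.

For a commensuration $\psi\in\varphi C$, let $\mu_\psi$ be the distribution of the orbit of $\psi^{-1}h'\tau$, for random $h'\in H'$. Then $\mu_\psi P_c$ is an average of distributions of the same form. By Proposition~\ref{prop:most}, for each $\kappa>0$ there is a finite set $\cB_\kappa$ of $H$-orbits of tuples to which every $\mu_\psi$ gives mass at least $1-\kappa$. It consists of the tuples located in a ball of computable radius, so its size is computably bounded.

Given a finite subset of $\cO$, choose a symmetric average $P$ of finitely many $P_c$ that has a communicating class containing both this subset and the support of $\mu_\varphi$. By the mean ergodic theorem in $\ell^2(\cO)$, the Ces\`aro averages of $\mu_\varphi P^j$ converge pointwise to the uniform distribution on this class if it is finite, and to $0$ otherwise. Hence the class has at most $2|\cB_{1/2}|$ elements, and therefore so does $\cO$. Now take the class to be all of $\cO$, and take $\kappa<1/(2|\cB_{1/2}|)$. We conclude that $\cO\subset\cB_\kappa$.
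\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Say that $x\in W$ and $p\in W'$ are \emph{related} if $(\tau_x,\varphi^{-1}\tau_p)$ is located in a ball of a fixed radius. By Proposition~\ref{prop:all}, applied to $\varphi$ and to $\varphi^{-1}$, we can compute a radius for which every $x$ and every $p$ is related to something. Suppose that $x_i$ is related to $p_i$ for $i=1,2$, and that $d(x_1,x_2)\le1$. As $\tau_{x_i}$ pins $x_i$, the tuple $(\varphi^{-1}\tau_{p_1},\varphi^{-1}\tau_{p_2})$ is located in a bounded ball. Then so is its image, which bounds $d(p_1,p_2)$. The same holds with the two groups exchanged. So the relation defines a quasi-isometry with computable constants. It is equivariant, so it induces $\varphi$.
\end{proof}

\section{Flaps}\label{sec:flaps}

Let $(W,\cL)$ be a rigid pair with colored lines, and let $C$ be as in Theorem~\ref{thm:equi}. In Section~\ref{sec:flapdef} we describe the components of the complement of a wall. In Section~\ref{sec:cutpaste} we show that commensurations can be cut and pasted along them, and in Section~\ref{sec:gluing} we assemble homeomorphisms from local data.

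Let $G$ be the closure of $C$ in $\Homeo(\partial W)$. By Theorem~\ref{thm:uniform}, $G$ consists of boundary maps of uniform quasi-isometries. So it is a locally compact convergence group, in which $W$ is discrete and cocompact. It preserves the colored lines, acts on $D$, and permutes the marks. An element fixes all marks in a large ball exactly when it moves a large ball by a bounded amount. Hence the pointwise stabilizers of large finite sets of marks are compact open subgroups and form a basis at the identity.

\subsection{Definition and combinatorics}\label{sec:flapdef}

For $s\in S$ and a component $Q$ of $\G^+\setminus\st(s)$, let $N(Q)$ be the set of vertices of $\lk(s)$ that have a $\G^+$-neighbor in $Q$. Stars and links are always taken in $\G$. Put
\[
X(s,Q)=\bigcup_{w\in W_{N(Q)},\ t\in Q}w\Lambda_t .
\]
A \emph{flap} is a $W$-translate of one of these sets.

\begin{lemma}\label{lem:flaps}
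The sets $wX(s,Q)$, for all $Q$ and all $wW_{N(Q)}\in W_{\lk(s)}/W_{N(Q)}$, are open and partition $\partial W\setminus\Lambda_s$. After the points fixed by $s$ are removed, their images in $D$ and the images of their $s$-translates are the components of $D\setminus\Fix(s)$.
\end{lemma}

\begin{proof}
A chamber $x\notin W_{\lk(s)}$ on the side of $1$ is uniquely of the form $wy$, where $w\in W_{\lk(s)}$ and no reduced word for $y\ne1$ begins in $\st(s)$. The possible first letters of $y$ form a clique, so they lie in one component $Q$. Label $x$ by $(wW_{N(Q)},Q)$. Adjacent chambers have the same label, because a step can change $w$ only by a letter commuting with $y$, and such a letter lies in $N(Q)$. The limit set of the chambers labeled $(W_{N(Q)},Q)$, with the limit set of the wall removed, is $X(s,Q)$. This proves the first statement. By the definitions of $Q$ and $N(Q)$, the two ends of a line not fixed by $s$ lie in the same set. So we obtain a partition of $D\setminus\Fix(s)$ into open sets.

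It remains to see that these sets are connected. For $t\notin\st(s)$, the image of $\Lambda_t$ in $D$ meets $\Fix(s)$ at most in the line $\partial\langle s,t\rangle$. Let $E_t$ be this image with that line removed. It is the image under folding of $D$, or of $D$ minus a point, so it is connected. If $t,t'\in Q$ are adjacent in $\G^+$, then $E_t$ meets $E_{t'}$. If $u\in N(Q)$ is adjacent in $\G^+$ to $t\in Q$, then $E_t$ meets $uE_t$. So the union of the $wE_t$ is connected.
\end{proof}

A flap is the interior of the closure of the preimage of the corresponding component in $D$, and we pass freely between the two. Its frontier in $D$ separates $D$, so has at least three points.

The chambers labeled $(W_{N(Q)},Q)$ are joined to the remaining chambers only by edges ending in $W_{N(Q)}$, and they become connected when $W_{N(Q)}$ is added. This has two consequences. First, if the cosets of $W_{N(Q)}$ corresponding to two translates of $X(s,Q)$ are far apart, then the translates are \emph{nested}: one of them or its complement is contained in the other or its complement. Second, the flaps form a \emph{null family}: for each $\eta>0$, there are only finitely many flaps $Y$ such that both $Y$ and its complement have diameter at least $\eta$.

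The flaps \emph{at the chamber $1$} are the \emph{positive} flaps $X(s,Q)$ and the \emph{negative} flaps $sX(s,Q)$. Those with $s=t$ or $t\in N(Q)$ are \emph{at the facet $t$}; they are also flaps at the chamber $t$. The lines at $1$ are the lines $\partial\langle a,b\rangle$, and those preserved by $t$ are at the facet $t$. We translate these terms to all chambers. Put $A_t=\bigcup_QX(t,Q)$. By Lemma~\ref{lem:flaps}, a line at $1$ which is not at the facet $t$ has both ends in $A_t$.

\begin{lemma}\label{lem:nested}
\mbox{}
\begin{enumerate}
\item If $t\in\lk(s)\setminus N(Q)$, then $X(s,Q)\cup sX(s,Q)\subset X(t,Q')$ for some $Q'$ with $s\in N(Q')$.
\item If a flap $Y$ at $1$ is not at the facet $t$, then either $Y\subset A_t$, or $Y$ is positive and its complement lies in $A_t$.
\item Every point of $\partial W$ lies in a negative flap at $1$. Every line which is not at $1$ has both ends in a single negative flap at $1$.
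\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set $Q\cup N(Q)$ is connected in $\G^+$. It misses $\st(t)$, because $t\notin N(Q)$ and $\G$ has no triangles. So it lies in one component $Q'$ of $\G^+\setminus\st(t)$. As $\G^+$ is connected, $s$ has a $\G^+$-neighbor in $Q\cup N(Q)$, so $s\in N(Q')$. Finally, $X(s,Q)$ lies in the union of the $\Lambda_a$ with $a\in Q\cup N(Q)$, and $X(t,Q')$ is $s$-invariant.

(2) Let $Y$ be a flap of $s$. By (1) we may assume $t\notin\st(s)$. Let $X_0$ be the flap of $s$ containing $\Lambda_t$, and let $X_1\subset A_t$ be the flap of $t$ containing $\Lambda_s$. Work in $D$. Any other flap of $s$ is connected and misses $\Fix(t)$, so it lies in one flap of $t$. Its frontier lies in $\Fix(s)$, all but at most one point of which is in $X_1$. So it lies in $X_1$. Hence the complement of $X_0$ lies in $A_t$.

(3) The given point or line lies strictly beyond some wall, and hence strictly beyond the wall of some $s\in S$. So it lies in a flap $wsX(s,Q)$, with $w\in W_{\lk(s)}$ shortest in its coset. If $w=1$ we are done. Otherwise let $w=t_1\cdots t_k$ be reduced, so that $t_k\notin N(Q)$. Consecutive letters do not commute, so (1) gives
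\[
wsX(s,Q)\subset t_1\cdots t_kA_{t_k}\subset t_1\cdots t_{k-1}A_{t_{k-1}}\subset\dots\subset t_1A_{t_1},
\]
with the flap lying in a single flap at each stage.
\end{proof}

\subsection{Cutting and pasting}\label{sec:cutpaste}

\begin{lemma}\label{lem:dihedral}
Let $Y\subset D$ be a flap of a reflection $t$, let $u\in G$, and let $J$ be the cyclic group generated by $tutu^{-1}$. Suppose that $\bar J$ is compact. Suppose also that there is a connected set $O\subset Y\cap uY$ such that $jO$ meets $O$ for all $j\in J$, while $t\bar JO$ misses $O$. Then $uY=Y$.
\end{lemma}

\begin{proof}
Let $F$ be the set of points of $D$ fixed by some element of $t\bar J$. It is closed, is invariant under $J$, and misses $O$. Let $E$ be the component of $D\setminus F$ containing $O$. Then $E$ is open, $JE=E$, and $E\subset Y\cap uY$. A frontier point of $E$ lies in $F$, and therefore in the closure of $tE$. Since $tE\subset tY$ and $tY$ is disjoint from $Y$, this point is not in $Y$. So $E$ is open and closed in $Y$, and $E=Y$. The same argument applies to $utu^{-1}\in tJ$ and gives $E=uY$.
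\end{proof}

\begin{cor}\label{cor:open}
\mbox{}
\begin{enumerate}
\item The stabilizer in $G$ of a flap contains the pointwise stabilizer of a computable finite set of marks. The $G$-translates of all flaps form a null family.
\item If $Y$ is a flap of $t$ with $sY=Y$, where $s$ is adjacent to $t$, and $u\in G$ fixes $\Lambda_s$ or $s\Lambda_s$ pointwise, then $uY=Y$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Let $Y$ be a flap of $t$. Choose limit sets of half-spaces $O$ and $O'$, with $O$ in the interior of $O'$, such that $O'\subset Y$ and $O'$ contains no end of a line fixed by $t$. The image of $O$ in $D$ is connected. Let $V$ be the pointwise stabilizer of a $t$-invariant finite set of marks, so large that $uO\cap O\ne\emptyset$ and $uO\subset O'$ for all $u\in V$. Such a set is computable from the constant in Theorem~\ref{thm:uniform}. For $u\in V$ we have $\bar J\le V$, so Lemma~\ref{lem:dihedral} gives $uY=Y$.

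Since $W\bs G/V$ is finite and $C$ is dense, $GY$ is a finite union of sets $WcY$ with $c\in C$. Each of these lies in finitely many homeomorphic images of $WY$, because $c$ commensurates $W$. So $GY$ is null.

(2) The group $J$ fixes the given half-space pointwise, so $\bar J$ is compact by the convergence property. Take $O$ to be a point of $Y$ in that half-space which is not an end of a line.
\end{proof}

\begin{lemma}\label{lem:cutpaste}
Let $Y$ be a flap. Suppose $c\in C$ preserves $Y$, fixes its frontier in $\partial W$ pointwise, and fixes each line with exactly one end in $Y$. Then the homeomorphism $c_Y$, equal to $c$ on $Y$ and to the identity elsewhere, lies in $G$.
\end{lemma}

\begin{proof}
We may assume $Y=X(s,Q)$; put $N=N(Q)$. By (F1), there is a finite-index normal subgroup $H_0\le[W,W]$ of $W$ such that $cH_0c^{-1}\le[W,W]$ and the distinct cosets $hW_N$, for $h\in H_0$, are as far apart as we please. For $h\in H_0\cap W_N$, the element $chc^{-1}h^{-1}$ of $[W,W]$ fixes at least three points of $D$, so is trivial. Hence $hch^{-1}$ depends only on the translate $hY$, for $h\in H_0$.

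The translates $hY$ are nested, so they are the edges of a tree on which $H_0$ acts. Each vertex $P$ corresponds to a closed piece of $\partial W$. Let $P_0$ be the endpoint of the edge $Y$ on the outside of $Y$, and call a vertex \emph{even} if it is at even distance from $P_0$. Define $c_P\in C$ by
\[
c_{P_0}=1,\qquad c_{P'}=c_P\,hch^{-1}\quad\text{if the edge $hY$ joins an even vertex $P$ to $P'$.}
\]
Then $c_P\in W$ for all even $P$, because $cH_0c^{-1}\le W$.

Enumerate the edges so that every initial segment spans a subtree containing $P_0$. Starting from the identity, modify the map on the far side of each edge in turn, replacing the map $c_P$ of its near vertex by that of its far vertex. These two maps agree on the frontier and have the same image on the far side, so each stage is a homeomorphism preserving the colored lines. The far sides and their images lie in null families, by Corollary~\ref{cor:open}(1). So the stages and their inverses converge uniformly, to a homeomorphism $\varphi$ and its inverse. Both are eventually constant on each line, since only finitely many far sides, or images of far sides, contain both of its ends. So $\varphi$ preserves the colored lines.

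If $\gamma\in H_0$ preserves the set of even vertices, then $\varphi\gamma\varphi^{-1}=c_{\gamma P_0}\gamma\in W$. These $\gamma$ form a subgroup of index at most $2$, whose conjugate by $\varphi$ acts cocompactly on triples and so has finite index in $W$. Thus $\varphi\in C$. As the cosets move apart, the far sides of all edges other than $Y$ become uniformly small, and $\varphi\to c_Y$.
\end{proof}

\subsection{Gluing}\label{sec:gluing}

\begin{prop}\label{prop:gluing}
Let $(\varphi_w)_{w\in W}$ be elements of $G$ such that $\varphi_w$ and $\varphi_{ws}$ always agree on each flap, and on each end of each line, at their common facet. Then $Y^*=\varphi_w(Y)$, for $Y$ a flap at $w$, depends only on $Y$. There is a homeomorphism $\varphi$ of $\partial W$ which preserves the colored lines and agrees with each $\varphi_w$ on the ends of the lines at $w$. Moreover, if $h\in W$ and $g\in G$ satisfy $(hY)^*=gY^*$ for all $Y$, then $\varphi h=g\varphi$.
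\end{prop}

\begin{proof}
Call the edge $(w,ws)$ \emph{outward} for $z\in\partial W$ if $z\in wsA_s$. In that case $z$ lies strictly beyond the wall crossed by the edge. Say that $z$ and $\zeta$ \emph{fit} at $w$ if $z$ and $\varphi_w^{-1}\zeta$ lie in the same flaps at $w$.

\emph{Step 1. If $z$ and $\zeta$ fit at $w$, and $(w,ws)$ is not outward for $z$, then they fit at $ws$.} The points $z$ and $\varphi_{ws}^{-1}\zeta$ lie in the same flaps at the common facet, so neither lies in $wsA_s$. By Lemma~\ref{lem:nested}(2), applied at $ws$, they also lie in the same remaining flaps at $ws$.

\emph{Step 2. Let $\Pi$ be a finite convex set of chambers. If no edge of $\Pi$ starting at $w$ is outward for $z$, then no edge of $\Pi$ directed away from $w$ is outward for $z$.} Otherwise, let $(v,vs)$ be such an edge with $v$ closest to $w$, and let $Y$ be the negative flap of $s$ at $v$ that contains $z$. Let $vt$ precede $v$ on a geodesic from $w$. If $Y$ is at the facet $t$ of $v$, then $(vt,vts)$ is outward. If not, then $Y\subset vA_t$ by Lemma~\ref{lem:nested}(2), and $(vt,v)$ is outward. Both contradict the choice of $v$.

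\emph{Step 3. Each $z$ fits with some $\zeta$ on all of $\Pi$, and each $\zeta$ with some $z$.} Given $z$, follow outward edges in $\Pi$ until none is available, at $w$ say. By Steps~1 and~2 we may take $\zeta=\varphi_wz$. Given $\zeta$, move from the current chamber $w$ along an edge of $\Pi$ that is outward for $\varphi_w^{-1}\zeta$. The reverse edge is not outward for any point that fits with $\zeta$ at the new chamber. So by Step~1 such a point fits with $\zeta$ at all earlier chambers, and lies beyond every wall crossed. Hence the walk is geodesic and stops, at $w$ say, and we take $z=\varphi_w^{-1}\zeta$.

By Step~3, any finitely many flaps satisfy exactly the same Boolean relations as their images. In particular $Y\mapsto Y^*$ is well defined and injective. By Corollary~\ref{cor:open}(1), $\diam Y^*\to0$ as $\diam Y\to0$. By Lemma~\ref{lem:nested}(3), the negative flaps across the edges leaving $\Pi$ cover $\partial W$, and they are small when $\Pi$ is large. So their images cover $\partial W$ and are small. We may therefore define continuous maps by
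\[
\{\varphi(z)\}=\bigcap_{Y\ni z}\overline{Y^*},\qquad \{\psi(\zeta)\}=\bigcap_{Y^*\ni\zeta}\overline Y .
\]
They are mutually inverse, because two flaps meet exactly when their images do. The last statement of the proposition is immediate.

Let $\xi$ be an end of a line at $w$. It lies in arbitrarily small flaps at chambers $w'$ along a track through $w$, and $\varphi_{w'}\xi=\varphi_w\xi$ for these chambers. So $\varphi\xi=\varphi_w\xi$. Finally, given a line $\ell$, walk as in Step~3, each time crossing a negative flap that contains both ends of $\varphi_w^{-1}\ell$. The walk is geodesic, so if it were infinite then the flaps crossed, and their images, would become small. Hence it stops. By Lemma~\ref{lem:nested}(3) it stops at a chamber $w$ such that $\varphi_w^{-1}\ell$ is a line at $w$. So $\ell$ is the image of a line under $\varphi$.
\end{proof}

\section{Equidistributed commensurations}\label{sec:equi}

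In this section we prove Theorem~\ref{thm:equi}, keeping the notation of Section~\ref{sec:flaps}. We construct compact open subgroups of $G$ in Section~\ref{sec:local}, prove a combinatorial result in Section~\ref{sec:chambers}, and combine the two in Section~\ref{sec:equiproof}.

\subsection{Local groups}\label{sec:local}

Let $U\le G$ be the subgroup preserving each flap at $1$ and fixing each end of each line at $1$. It is open by Corollary~\ref{cor:open}(1). It is also compact. Otherwise the attracting point of an unbounded sequence in $U$ would lie in the closure of every flap at $1$, and hence in the limit sets of two distinct walls.

Let $F_s$ be the group generated by the elements of $G$ that are supported in a single flap $X(s,Q)$. It is normalized by $U$. Put $P_s=F_sU$.

\begin{lemma}\label{lem:Ps}
We have $F_s\le sUs\le P_s$. Hence $P_s$ is a compact open subgroup which is normalized by $s$, and which fixes each flap and each end of each line at the facet $s$.
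\end{lemma}

\begin{proof}
Let $u\in G$ be supported in $sX(s,Q)$. It preserves the flaps of $s$. It preserves the other flaps at the facet $s$ by Corollary~\ref{cor:open}(2), and the remaining flaps at $1$ by Lemma~\ref{lem:nested}(2). It fixes one end, hence both ends, of each line at $1$. So $u\in U$, and $F_s\le sUs$.

For the second inclusion it suffices to treat $u\in sUs\cap C$, since $C$ is dense and $U$ is open. Put $c=u\cdot su^{-1}s\in uU$. Both factors preserve each $X(s,Q)$. Since $s$ fixes the frontier of $X(s,Q)$, and fixes each line with exactly one end in $X(s,Q)$, so does $c$. By Lemma~\ref{lem:cutpaste}, the map $f$ equal to $c$ on $A_s$ and to the identity elsewhere lies in $F_s$. Both $f$ and $c$ fix the flaps and the ends of the lines at the facet $s$. They agree on the other flaps and lines at $1$, because each of these, or its complement, lies in $A_s$. So $u\in cU=fU$.

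The remaining statements follow, since $sP_ss=(sF_ss)(sUs)\subset UP_s=P_s$.
\end{proof}

\begin{lemma}\label{lem:Pst}
If $s$ and $t$ are adjacent, then $P_{st}=P_sP_t$ is a compact open subgroup normalized by $s$ and $t$.
\end{lemma}

\begin{proof}
Write $F_s=F_s^\times F_s^\circ$, where $F_s^\times$ is generated by the elements supported in a flap $X(s,Q)$ with $t\in N(Q)$, and $F_s^\circ$ by the remaining generators. Decompose $F_t$ in the same way with respect to $s$. By Lemma~\ref{lem:nested}(1), $F_s^\circ\le F_t^\times$ and $F_t^\circ\le F_s^\times$. By Lemma~\ref{lem:Ps}, $F_s$ preserves the flaps of $t$ at the facet $s$, so it normalizes $F_t^\times$. Likewise $F_t$ normalizes $F_s^\times$, and $U$ normalizes both. Hence $P_sP_t=F_s^\times F_t^\times U$ is a group. Conjugation by $s$ preserves $F_t^\times$ and $P_s$, so it preserves this group. The same holds for $t$.
\end{proof}

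\subsection{Chamber systems}\label{sec:chambers}

We consider a finite set $\cC$ with a \emph{parity} map $\cC\to(\Z/2)^S$ and, for each $s\in S$, a partition into \emph{$s$-panels}. For adjacent $s$ and $t$, the classes of the equivalence relation generated by the $s$- and $t$-panels are called \emph{residues}. We say that $\cC$ is \emph{admissible} if:
\begin{enumerate}
\item on each $s$-panel, the $s$-coordinate of the parity takes both values equally often, and the other coordinates are constant; and
\item within each residue, every $s$-panel meets every $t$-panel in the same number of elements.
\end{enumerate}

\begin{prop}\label{prop:building}
If $\cC$ is admissible, there are a finite nonempty right $W$-set $\Omega$ and a map $\pi\colon\Omega\to\cC$ with fibers of equal size, such that $\pi(\omega)$ and $\pi(\omega s)$ always lie in the same $s$-panel and have different parity.
\end{prop}

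\begin{proof}
Form a square complex with one vertex for each element, each panel and each residue of $\cC$. Join each element to its panels and each panel to its residues, and attach one square for each element and each edge of $\G$. It suffices to treat each component of this complex separately, and then take suitable numbers of copies of the resulting $W$-sets.

The link of an element is $\G$, and the link of a panel is a complete bipartite graph. The link of a residue is a bipartite graph with parts $I$ and $I'$, in which each $i\in I$ is joined to each $i'\in I'$ by the same number $m$ of edges. Label these $m$ edges by $\Z/m$. The complete bipartite graph on $I\times\Z/m$ and $I'\times\Z/m$ covers the link, by sending the edge from $(i,a)$ to $(i',a')$ to the edge from $i$ to $i'$ labeled $a-a'$. This is a regular cover with group $\Z/m$. Place this group at the residue vertex, with this cover as the link of the local development.

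We obtain a nonpositively curved complex of groups. By \cite[Theorem~III.$\mathcal C$.4.17]{BH} it is the quotient of a CAT(0) square complex $\Delta$ by a proper cocompact action of a group $B$. Every square of $\Delta$ has a vertex with link $\G$, which has girth at least $5$. So $\Delta$ contains no flat plane, and $B$ is hyperbolic.

The elements of $\Delta$ form a free $B$-set with quotient $\cC$, and each panel of $\Delta$ maps bijectively to a panel of $\cC$. In each residue of $\Delta$, every $s$-panel meets every $t$-panel exactly once. So the $t$-panels identify the $s$-panels of a residue with one another, preserving the $s$-coordinate of the parity.

Consider the subgraph of $\Delta$ spanned by the $s$-panels and the residues containing them. Its components are convex trees. Along such a tree, the identifications just described identify all the $s$-panels with a single finite set, the set of \emph{branches} of the tree. The stabilizer of the tree acts cocompactly on it and permutes its branches. The kernel of this permutation action is quasiconvex in $B$, hence separable by (F1). There are finitely many orbits of trees, so $B$ has a finite-index normal subgroup $B_0$ whose tree stabilizers all act trivially on branches.

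For each tree choose a perfect matching between its branches of the two $s$-parities, and do so $B_0$-equivariantly. This defines an involution $\iota_s$ on the elements of $\Delta$ for each $s\in S$. A residue of $\Delta$ is the product of two sets of branches, with $\iota_s$ acting on one factor and $\iota_t$ on the other. So $\iota_s$ and $\iota_t$ commute when $s$ and $t$ are adjacent. Take $\Omega$ to be the set of $B_0$-orbits of elements.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:equi}}\label{sec:equiproof}

Put $\tilde G=G\times(\Z/2)^S$, and let $\tilde s=(s,e_s)$, where $e_s$ is the standard basis vector. By Lemmas~\ref{lem:Ps} and~\ref{lem:Pst}, we have compact subgroups $\tilde P_s=P_s\langle\tilde s\rangle$ and $\tilde P_{st}=P_{st}\langle\tilde s,\tilde t\rangle$. Since $P_s\,(sP_ts)=sP_{st}s=P_{st}$, we have $\tilde P_{st}=\tilde P_s\tilde P_t$.

Let $\cC$ be the finite set $H\bs\tilde G/U$. Its $s$-panels are the fibers of the map to $H\bs\tilde G/\tilde P_s$. As $H$ is discrete and torsion-free, it acts freely on $\tilde G/\tilde P_s$ and on $\tilde G/\tilde P_{st}$. So each panel is a copy of $\tilde P_s/U$, and each residue is a copy of $\tilde P_{st}/U$. Hence $\cC$ is admissible. Let $\pi\colon\Omega\to\cC$ be given by Proposition~\ref{prop:building}.

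Fix $\omega\in\Omega$. Panels and residues lift bijectively to $\tilde G/U$, and $\Sigma$ is simply connected. So the map $w\mapsto\pi(\omega w)$ lifts to $\tilde G/U$, uniquely up to the action of $H$. Forgetting parity, we obtain cosets $g_wU$ with $g_{ws}\in g_wP_ss$. By Lemma~\ref{lem:Ps}, the elements $\varphi_w=g_ww^{-1}$ satisfy the hypothesis of Proposition~\ref{prop:gluing}. Call the resulting homeomorphism $\varphi_\omega$.

Uniqueness of the lift shows that $H\varphi_{\omega w}=H\varphi_\omega w$ for all $w\in W$. In particular, $\varphi_\omega$ conjugates the stabilizer of $\omega$ into $H$. The conjugate acts cocompactly on triples, so has finite index in $H$. Thus $\varphi_\omega\in C$.

By equivariance, it suffices to prove equidistribution for an oriented line $\ell$ at $1$. Then $\varphi_\omega\ell=g_1\ell$. So for $b=H\ell'$, the number of $\omega$ with $\varphi_\omega\ell\in b$ is proportional to
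\[
\bigl|\,H_{\ell'}\bs\{g\in G:g\ell=\ell'\}/U\,\bigr|.
\]
As a function of the group $H_{\ell'}$, this number is invariant under conjugation, and is multiplicative in the index because the action is free. So it is proportional to the length of $b$.

Finally, suppose that $H=\psi^{-1}[W',W']\psi$. By Corollary~\ref{cor:open}(1), $U$ contains the stabilizer of a computable finite tuple of marks. By Proposition~\ref{prop:all}, the images of this tuple under all commensurations to $(W',\cL')$ lie in a computably bounded number of $[W',W']$-orbits. This bounds $|\cC|$. There are finitely many admissible systems of at most this size, and for each of them we can find a set $\Omega$ as in Proposition~\ref{prop:building} by exhaustive search. The largest of these sets gives the required bound. \qed

\section{Necessary conditions}\label{sec:necessary}

In this section we prove that the condition in Theorem~\ref{thm:class} is necessary. Suppose that $W$ and $W'$ are commensurable. Both act faithfully on their boundaries. So we may regard them as subgroups of $\Homeo(\partial W)$ whose intersection $W_0$ has finite index in each, and then $T=T'$. Let $\Comm$ be the commensurator of $W$ in $\Homeo(\partial W)$, and color $T$ by the orbits of $\Comm$. Then (B1) holds; write $k_\eps$ for the number of edges of color $\eps$ at an incident Type~1 vertex.

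\subsection{A Markov chain}

Choose finitely many elements of $\Comm$ so that any two $W$-orbits of the same color are related by one of them. Let $H\le W$ be a finite-index normal subgroup which each of them conjugates into $W$. Let $\gamma=\varphi x$, where $\varphi$ is chosen uniformly from these elements and $x$ is chosen uniformly from $H\bs W$. Applying $\gamma$ defines an irreducible Markov chain on the $W$-orbits of each color. Let $\nu$ denote its unique stationary distribution, on every color at once.

Since $\gamma$ acts on $T$ by automorphisms, the stationary distributions on edges and on vertices are related in two ways. First, a uniformly random edge of color $\eps$ at a $\nu$-random Type~1 vertex has a stationary distribution. Second, the Type~2 endpoint of a $\nu$-random edge has a stationary distribution. So if $e$ is an edge of color $\eps$ at a Type~1 vertex $c$, and $v$ is a Type~2 vertex incident to color $\eps$, then
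\begin{equation}\label{eq:nu}
\nu(e)=\frac{[W_c:W_e]\,\nu(c)}{k_\eps},\qquad \nu(v)=\sum_{e}\nu(e),
\end{equation}
where the sum is over the $W_v$-orbits of edges of color $\eps$ at $v$.

We can identify $\nu$ on hanging vertices and on edges at rigid vertices. If $z$ is a hanging vertex, let $m=|\chi|$ on the groups commensurable with $W_z$. If $z$ is an edge at a rigid vertex, let $m$ be a length function on the groups commensurable with $W_z$; by Theorem~\ref{thm:uniform} it can be chosen invariant under $\Comm$. In both cases $m$ is invariant under conjugation and multiplicative in the index. Give the orbit $Wz$ the mass $m(W_z)$. For fixed $\varphi$, the mass that the chain sends to the orbit $Wy$ is
\[
\frac1{[W:H]}\sum_{Hz\,:\ \varphi z\in Wy}m(H_z)=\frac{[W:\varphi H\varphi^{-1}]}{[W:H]}\;m(W_y).
\]
Total mass is preserved, so the ratio of indices is $1$. Thus the masses are stationary, and
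\begin{equation}\label{eq:m}
\nu(z)=[W:W_0]\,\frac{m(W_z)}{m_0},
\end{equation}
where $m_0$ is the sum of $m$ over the $W_0$-orbits of the color of $z$.

\subsection{The weights}

Put $w(c)=\nu(c)/[W:W_0]$, and define weights for $W'$ in the same way from a Markov chain for $W'$. By \eqref{eq:nu} and \eqref{eq:m}, the ratio in (B2) equals $k_\eps/m_0$. Similarly, an edge $e$ of color $\eps$ at a rigid vertex has $w(e)=k_\eps\,m(W_e)/m_0$. The constants $k_\eps/m_0$ are the same for $W$ and for $W'$. So (B2) holds, and (B3) holds with commensurations obtained by restricting elements of $\Comm$. \qed

\section{Sufficient conditions}\label{sec:sufficient}

In this section we complete the proof of Theorem~\ref{thm:class}. Given a balanced coloring, we pass to graphs of spaces in Section~\ref{sec:spaces}, cover their vertex spaces in Section~\ref{sec:pieces}, and glue the covers in Section~\ref{sec:assemble}. The conditions on the weights are homogeneous and linear with rational coefficients, so we may assume that the weights are integers.

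\subsection{Graphs of spaces}\label{sec:spaces}

By (F1), $W$ has a torsion-free normal subgroup of finite index in which each edge group equals the adjacent Type~1 vertex group, and each hanging vertex group is that of an orientable surface of positive genus. This subgroup is the fundamental group of a finite graph of spaces $\cX$. It has an oriented circle for each Type~1 vertex. For each Type~2 vertex $v$ it has an aspherical space $\cX_v$ with \emph{boundary circles}, each of which is attached to a Type~1 circle by a homeomorphism. Construct $\cX'$ from $W'$ in the same way.

Circles inherit colors and weights, and a circle covering $b$ with degree $j$ is given the weight $jw(b)$. Conditions (B1)--(B3) continue to hold. There are positive rational numbers $a_\eps$ and $\vol(v)$ such that, for every Type~2 vertex $v$ of $\cX$ or $\cX'$ and every edge color $\eps$ incident to it,
\begin{equation}\label{eq:vol}
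\sum_{b\subset\partial\cX_v\text{ of color }\eps}w(b)=a_\eps\vol(v).
\end{equation}
For hanging vertices this is (B2), with $\vol=|\chi|$. For rigid vertices, (B3) and Theorem~\ref{thm:uniform} show that every color-preserving commensuration between vertex groups of the same color preserves the weights of all lines. So the left-hand sides of \eqref{eq:vol} for two such vertices are proportional, and \eqref{eq:vol} defines $\vol$ up to scale on each color.

Let $w(\gamma)$ be the total weight of the Type~1 circles of color $\gamma$ in $\cX$, and let $\vol(\sigma)$ be the total volume of the Type~2 vertices of color $\sigma$ in $\cX$. If $\eps$ joins $\gamma$ to $\sigma$, then summing \eqref{eq:vol} gives
\begin{equation}\label{eq:sum}
k_\eps\,w(\gamma)=a_\eps\vol(\sigma).
\end{equation}

\subsection{Covering the vertex spaces}\label{sec:pieces}

Let $v$ and $v'$ be Type~2 vertices of the same color in $\cX$ and $\cX'$. A \emph{piece} for $(v,v')$ consists of finite, possibly disconnected, covers of $\cX_v$ and $\cX'_{v'}$, together with a homotopy equivalence between them which restricts to a color-preserving homeomorphism on the boundary circles. A boundary circle of the piece has \emph{type} $(b,b',\pm)$ if it covers $b$ and $b'$, where the sign compares the two induced orientations.

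\begin{lemma}\label{lem:pieces}
For every sufficiently divisible $L$, there are a piece for $(v,v')$ and a number $\lambda>0$ with the following properties. Each boundary circle has weight $L$ in both covers. For all $b$ and $b'$ of the same color $\eps$, and for each sign, there are exactly $\lambda\,w(b)w(b')/a_\eps$ circles of type $(b,b',\pm)$.
\end{lemma}

\begin{proof}
Suppose that $v$ is hanging. Choose $\lambda$ so that all the numbers $\lambda\,w(b)w(b')/a_\eps$ are even integers. Prescribe this many circles for each pair $(b,b')$, of degree $L/w(b)$ over $b$ and of degree $L/w(b')$ over $b'$. By \eqref{eq:vol}, the total degree over each $b$ is $\lambda L\vol(v')$, and the total degree over each $b'$ is $\lambda L\vol(v)$. We may take both degrees to be even, and then (F3) gives connected covers with these boundary data. Both covers have Euler characteristic $-\lambda L\vol(v)\vol(v')$, and they have the same number of boundary circles. So there are homeomorphisms between them, of both orientations, that match the circles as prescribed. Take one copy with each orientation.

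Suppose that $v$ is rigid. By (B3), there is a color-preserving commensuration $\psi$ from $v$ to $v'$, and the group $C$ of the rigid pair at $v$ is transitive on the lines of each color. It is then transitive on the oriented lines of each color, since every line is reversed by a reflection. Apply Theorem~\ref{thm:equi} with $H=\psi^{-1}\pi_1(\cX'_{v'})\psi$.

The $\pi_1(\cX_v)$-set $\Omega$ defines a cover of $\cX_v$, and the commensurations $\psi\varphi_\omega$ make it into a piece. Each boundary circle has the same weight in the two covers. The circles over $b$ have total weight $|\Omega|\,w(b)$. By Theorem~\ref{thm:equi} and \eqref{eq:vol}, those of type $(b,b',\pm)$ account for the proportion $w(b')/(2a_\eps\vol(v'))$ of this weight.

By (F2), for sufficiently divisible $L$ each component of the piece has a finite cover in which all boundary circles have weight exactly $L$. Take enough copies of these covers that they have the same total degree over every component. This multiplies all the total weights by one number, and the lemma follows.
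\end{proof}

\subsection{The common cover}\label{sec:assemble}

Fix $L$ divisible by all the weights, and such that Lemma~\ref{lem:pieces} holds for all pairs $(v,v')$. Let $n$ be a sufficiently divisible integer. Consider Type~1 circles $c\subset\cX$ and $c'\subset\cX'$ of the same color $\gamma$, a sign, and a color-preserving bijection from the edges at $c$ to the edges at $c'$. Such bijections exist by (B1). For each such choice take
\[
\frac{n\,w(c)\,w(c')}{2\,w(\gamma)\prod_\eps k_\eps!}
\]
circles of weight $L$, covering $c$ and $c'$ with the given sign; the product is over the colors $\eps$ at $\gamma$. Give each of these circles one \emph{slot} of type $(b,b',\pm)$ for each pair $(b,b')$ matched by its bijection.

A proportion $1/k_\eps$ of the bijections match a given pair $(b,b')$ of color $\eps$. So by \eqref{eq:sum}, the number of slots of type $(b,b',\pm)$ is
\[
\frac{n\,w(b)\,w(b')}{2k_\eps w(\gamma)}=\frac{n}{2\vol(\sigma)}\cdot\frac{w(b)\,w(b')}{a_\eps}.
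\]
For each pair $(v,v')$ of color $\sigma$, take $n/(2\lambda\vol(\sigma))$ copies of the piece from Lemma~\ref{lem:pieces}. There are then equally many boundary circles and slots of each type, so we can match them.

Gluing the covers of the spaces $\cX_v$ according to this matching gives a finite cover of $\cX$. Gluing the covers of the spaces $\cX'_{v'}$ gives a finite cover of $\cX'$. Since the signs agree, corresponding attaching maps are homotopic, and the two covers are homotopy equivalent. Passing to a component, we see that $W$ and $W'$ are commensurable. \qed

\section{The algorithm}\label{sec:algorithm}

In this section we prove Theorem~\ref{thm:main}. We first deal with rigid pairs.

\begin{lemma}\label{lem:decide}
Given two rigid pairs with invariantly colored lines, one can decide whether there is a color-preserving commensuration between them, and find one if there is. The same holds if the commensuration is required to take a given line $\ell$ to a given line $\ell'$.
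\end{lemma}

\begin{proof}
Suppose that such a commensuration $\psi$ exists, and apply Theorem~\ref{thm:equi} with $H=\psi^{-1}[W',W']\psi$. For a suitable $\omega$ and a suitable representative $\varphi_\omega$, the commensuration $\psi\varphi_\omega$ again takes $\ell$ to $\ell'$. It conjugates the stabilizer of $\omega$, which is torsion-free and of computably bounded index in $W$, to a subgroup of $W'$. By Lemma~\ref{lem:average} this subgroup also has computably bounded index.

So it suffices to list the finitely many pairs of torsion-free subgroups within these bounds. For each pair, we list the finitely many color-preserving ways of matching generators of the line stabilizers, up to conjugacy, that match the $W$-orbit of $\ell$ with the $W'$-orbit of $\ell'$ at least once. Dahmani and Guirardel~\cite{DG} give an algorithm deciding whether there is an isomorphism between two hyperbolic groups that takes each element of one finite list to a conjugate of the corresponding element of another. We apply it to each matching. If an isomorphism exists, we find one by search, and compose it with elements of $W$ and $W'$ so that it takes $\ell$ to $\ell'$.
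\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The number of ends, being cocompact Fuchsian, and splitting over a $2$-ended subgroup are commensurability invariants, and can be read from the defining graph \cite{Davis,DT}. Any two finite groups are commensurable, as are any two $2$-ended groups and any two cocompact Fuchsian groups. If the two groups are $1$-ended and do not split, we use Lemma~\ref{lem:decide} with no lines.

Suppose they are $1$-ended, are not Fuchsian, and split. Compute their JSJ decompositions \cite{DT}. Up to renaming colors, there are finitely many invariant colorings. For each, we check (B1), and we use Lemma~\ref{lem:decide} to look for the commensurations in (B3), one for each pair of orbits of edges. By Theorem~\ref{thm:uniform}, the equation between weights imposed by (B3) does not depend on which commensuration is found. So (B2) and (B3) become a finite system of linear equations with rational coefficients, and we decide whether it has a positive solution. Theorem~\ref{thm:class} then gives the answer.

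Finally, suppose that both groups have infinitely many ends. Cutting the graphs along separating cliques gives their decompositions over finite groups, with special subgroups as vertex groups \cite{MT}. From this we compute a torsion-free subgroup of finite index of the form $G_1*\dots*G_n*F_k$, where $F_k$ is free of rank $k$ and each $G_i$ has finite index in a $1$-ended special subgroup. We do the same for the second group, and we sort all the $1$-ended factors into commensurability classes using the previous cases.

Isomorphic finite-index subgroups of a non-elementary hyperbolic group have the same index \cite{Laz}. So each class $j$ carries a volume function which is multiplicative in the index, and we can compute it by searching for commensurations. Let $V_j$ be the total volume of the factors in class $j$. By the Kurosh subgroup theorem, the vector
\[
\bigl((V_j)_j,\ n+k-1\bigr)
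\]
is multiplied by the index on passing to a finite-index subgroup. So commensurable groups have proportional vectors.

Conversely, suppose that the vectors are proportional. For each $j$, choose a group $K_j$ that embeds with finite index in all the factors of class $j$, in both groups. Let each such factor act on a common finite set as a union of copies of its action on the cosets of $K_j$. A point stabilizer is then a finite-index subgroup which is a free product of $n_j$ copies of each $K_j$ and a free group of some rank $k$. The vectors $((n_j)_j,k-1)$ obtained from the two groups are positively proportional. If $k=0$ for one group, the vectors are therefore equal. Otherwise, cyclic covers along a free generator multiply them by arbitrary positive integers, so we can make them equal. In either case the groups are commensurable.
\end{proof}

\section{Discussion}

Our results do not cover hyperbolic right-angled Coxeter groups of dimension three or more, and in this section we indicate where dimension two is used.

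The arguments of Sections~\ref{sec:necessary} and~\ref{sec:sufficient} need only the conclusions of Theorems~\ref{thm:uniform} and~\ref{thm:equi} for the rigid vertex groups. In Section~\ref{sec:uniform}, the dimension matters mainly when there are no lines, where we use classes in $H^2_c$ as marks. Some replacement is needed in general. Indeed, Theorem~\ref{thm:uniform} with a totally disconnected closure $G$ cannot hold for an arithmetic reflection group of $\mathbb H^3$, whose commensurator is dense in the isometry group.

The main obstruction is in Proposition~\ref{prop:building}. In dimension two, each residue can be replaced by a product independently of the others. In higher dimensions these replacements must be compatible within residues of rank three, and we do not know how to arrange this. We have also made no attempt to estimate the running time of our algorithm, since the bound in Theorem~\ref{thm:equi} comes from a search whose termination depends on Agol's theorem.

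\end{document}
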